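# Proper posteriors give geometrically ergodic Gibbs samplers: the horseshoe, linear mixed models, and other Gaussian scale hierarchies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard Gibbs samplers for horseshoe regression, with untruncated half-Cauchy priors on the local and global scales, are geometrically ergodic for every design matrix. We also prove that the block Gibbs sampler for the general linear mixed model is geometrically ergodic if and only if the posterior is proper. Both results come from one theorem. In a large class of conditionally Gaussian models, propriety alone gives a spectral gap for every Gibbs sampler that updates the Gaussian variables jointly.

## 1. Introduction

### 1.1 The problems and the best previous results

**The horseshoe.** For $y\in\mathbb R^N$ and $X\in\mathbb R^{N\times p}$, the horseshoe model of Carvalho, Polson and Scott [6] is

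$$
y\mid\beta,\sigma^2\sim \mathrm N(X\beta,\sigma^2I),\qquad \beta_j\mid\sigma,\tau,\lambda\sim \mathrm N(0,\sigma^2\tau^2\lambda_j^2),\qquad \lambda_j,\tau\sim \mathrm C^+(0,1). \tag{1}
$$

The prior on $\sigma^2$ is proportional to $(\sigma^2)^{-a_0-1}e^{-b_0/\sigma^2}$, with $b_0\ge0$. Existing proofs of geometric ergodicity change the prior or restrict the design.

- Johndrow, Orenstein and Bhattacharya [12] truncate the local and global scales.
- Biswas, Bhattacharya, Jacob and Johndrow [5] remove the local truncation, but need a compactly supported global prior.
- Bhattacharya, Khare and Pal [4] need a finite negative prior moment of $\tau^2$ of order about $p/2$. Under the half-Cauchy prior, the negative moment of order $1/2$ is already infinite.
- Hamura [9] treats a reparametrized sampler with global prior $(\tau^2)^{a-1}(c+\tau^2)^{-a-b}$, assuming $a/p>\log2-1/2$. For the half-Cauchy prior $a=1/2$, so this forces $p\le2$. He also constructs a new non-centred sampler that is geometrically ergodic under the half-Cauchy prior, but it requires $X^\top X$ to be invertible.

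To my knowledge, no previous result covers the standard samplers for (1), and none covers any Gibbs sampler for (1) when $p>\max(N,2)$.

**Linear mixed models.** Román and Hobert [17] gave sufficient conditions for geometric ergodicity of the block Gibbs sampler under improper priors. They noted that "the best result we could possibly hope to obtain is that the Gibbs–Markov chain is geometrically ergodic whenever the posterior is proper". Their conditions are strictly stronger than propriety. De la Cruz and Humeniy [8] recently treated heavy-tailed errors and random effects under proper priors, with conditions linking the prior shapes to the design.

### 1.2 What is new

Theorem 1 shows that propriety implies geometric ergodicity in a class containing all these Gaussian scale hierarchies with their usual priors. Its main consequences are as follows.

1. The samplers of Makalic–Schmidt [14], Bhattacharya–Khare–Pal and Johndrow–Orenstein–Bhattacharya are geometrically ergodic for the unmodified model (1), for all $N,p,X,y$ giving a proper posterior (Theorem 10).
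2. The Román–Hobert sampler is geometrically ergodic exactly when the posterior is proper (Corollary 11). The shape and design conditions of [8] are also unnecessary for the usual continuous mixing laws.

The method also applies to multivariate Student-$t$ regression (Corollary 12).

### 1.3 Method

The starting point is an idea used by Awadelkarim, Bolin, Jin, Simas and Wallin [1] for models with independent mixing variables and fixed hyperparameters. They pass to the chain on the mixing variables and expand Gaussian determinants in minors. Since the principal minors are nonnegative, they can compare the resulting polynomials term by term, uniformly over all variances. In this way they bound the conditional mean, a bound related to that of Stewart [19].

We apply this positivity to the whole marginal density of the log-scales. Integrability then forces the density to increase, at every distant point, along one of finitely many directions. This yields a Poincaré inequality, and no model-specific drift function is needed.

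Three other known ideas enter. Integrability criteria based on Newton polytopes are classical; see [15]. Proposition 6 is a discrete analogue of the Lyapunov method for Poincaré inequalities [2]. The transfer of a spectral gap between scans is the solidarity principle of [7, 13]. We prove everything we need from these sources.

## 2. The main theorem

An *exponential sum* on $\mathbb R^d$ is a nonempty finite sum $\sum_\alpha c_\alpha e^{\alpha\cdot u}$ with all $c_\alpha>0$. Let $\mathcal S$ be the set of quotients of two exponential sums. It is closed under addition, multiplication and division. Let $\mathcal L$ be the real linear span of $\{\log F:F\in\mathcal S\}$. It contains all affine functions.

A *Gaussian scale hierarchy* is a probability density on $\mathbb R^m\times\mathbb R^d$, with $m,d\ge1$, of the form

$$
\pi(\theta,u)=\exp\{-U_0(u)-H(\theta,u)\},\qquad H(\theta,u)=\sum_{k=1}^{k_0}w_k(u)\,q_k(\theta). \tag{2}
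$$

Here $U_0\in\mathcal L$, $w_k\in\mathcal S$, and each $q_k\not\equiv0$ is a nonnegative polynomial of degree at most two. Constant $q_k$ are allowed. After adding a constant to $U_0$, we may and do assume that one term of $H$ has $w_k=q_k=1$. Thus $H\ge1$.

Typically $u$ lists the logarithms of the scale parameters. Gamma, inverse gamma, generalized inverse Gaussian (GIG), half-$t$, beta-prime and improper power priors all fit (2). So do beta priors, on the logit scale. Such coordinatewise changes of variable do not affect a Gibbs sampler.

Regard the whole vector $\theta$ as coordinate $0$, and $u_j$ as coordinate $j$. For a block $B\subseteq\{0,\dots,d\}$, let $P_B$ be the kernel that redraws the coordinates in $B$ given all the others. Write $P_j=P_{\{j\}}$. On $L^2(\pi)$, $P_B$ is the orthogonal projection onto the functions that do not depend on the coordinates in $B$.

Let $\mathcal X_0=\{(\theta,u):q_k(\theta)>0\text{ for all }k\}$. Its complement is Lebesgue-null. On $\mathcal X_0$, set

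$$
\Lambda(\theta)=\sum_k\max\{0,-\log q_k(\theta)\},\qquad V(\theta,u)=H(\theta,u)+|u|+\Lambda(\theta)\ \ge1 .
$$

**Theorem 1.** *Let $\pi$ be a Gaussian scale hierarchy. Let $B_1,\dots,B_b$ be any blocks, possibly overlapping, that cover $\{0,\dots,d\}$, and put $P=P_{B_1}\cdots P_{B_b}$. There are $C<\infty$ and $\rho,\gamma\in(0,1)$ such that:*

**(a)** *For all $f\in L^2(\pi)$, $\ \operatorname{Var}_\pi f\le C\sum_{j=0}^d\|f-P_jf\|^2$.*

**(b)** *For all $f\in L^2(\pi)$ with mean zero, $\|Pf\|\le\rho\|f\|$. Every random scan of these blocks with positive selection probabilities also has a spectral gap.*

**(c)** *All the updates are well defined on $\mathcal X_0$, and for every $x\in\mathcal X_0$ and $n\ge1$,*

$$\|P^n(x,\cdot)-\pi\|_{\rm TV}\le Ce^{V(x)}\gamma^n .$$

If $0\in B_1$, the initial value of $\theta$ is irrelevant, so (c) covers every starting point.

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They do not depend on the state or on the test function.

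## 3. The marginal density of the scales

Call a probability density $\mu$ on $\mathbb R^d$ *tame* if

$$
\mu=e^{-\Phi},\qquad \Phi=U+R,\qquad U\in\mathcal L,\quad R\in\mathcal S,\quad R\ge1 .
$$

**Lemma 2.** *The $u$-marginal $\mu$ of (2) is tame, with $R(u)=\min_\theta H(\theta,u)$. Given $u$, the vector $\theta$ is Gaussian and $H-R\sim\mathrm{Gamma}(m/2,1)$.*

*Proof.* A nonnegative quadratic polynomial is a sum of squares of affine functions. Hence $H=(A\theta-z)^\top W(u)(A\theta-z)$, where $A$ and $z$ are fixed and $W$ is diagonal with entries in $\mathcal S$. Integrability forces $A$ to have rank $m$.

Put $\tilde A=[A\ z]$. The Cauchy–Binet formula gives

$$
\begin{aligned}
D_0&:=\det(A^\top WA)=\sum_{|I|=m}(\det A_I)^2\prod_{i\in I}W_{ii},\\
D_1&:=\det(\tilde A^\top W\tilde A)=\sum_{|I|=m+1}(\det \tilde A_I)^2\prod_{i\in I}W_{ii},
\end{aligned}\tag{3}
$$

where $I$ ranges over sets of rows. By the Schur complement formula, $D_1/D_0=R\ge1$. So neither sum vanishes, and $D_0,D_1,R\in\mathcal S$.

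Completing the square shows that $\theta\mid u$ is Gaussian with covariance $(2A^\top WA)^{-1}$, that $2(H-R)$ is $\chi^2_m$, and that $\mu\propto e^{-U_0}D_0^{-1/2}e^{-R}$. ∎

The logarithm of an exponential sum is smooth and Lipschitz. It differs from $\max_\alpha\alpha\cdot u$ by a bounded function. Therefore every $U\in\mathcal L$ is smooth and Lipschitz, the limit

$$\bar U(v)=\lim_{t\to\infty}U(tv)/t$$

is continuous and positively homogeneous, and $U-\bar U$ is bounded.

In the rest of this section and in Section 4, $\mu$ is any tame density. We write $r=\log R\in\mathcal L$. Since $R\ge1$, we have $\bar r\ge0$.

**Lemma 3.** *If $v\ne0$ and $\bar r(v)=0$, then $\bar U(v)>0$. Moreover, for some $C_0>0$,*

$$U(u)+C_0\log R(u)\ge c|u|-C .$$

*Proof.* Suppose $\bar r(v)=0$ and $\bar U(v)\le0$. Then $R$ and $U$ are bounded above on the tube $\{tv+s:t\ge0,\ |s|\le1\}$. This tube has infinite volume, which contradicts the integrability of $\mu$.

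It follows that the open sets $\{v:\bar U(v)+C_0\bar r(v)>0\}$, which increase with $C_0$, cover the unit sphere. By compactness, one of them covers it. The inequality follows by homogeneity. ∎

**Lemma 4.** *There is a finite set $\mathcal V$ of unit vectors with the following property. Whenever $|u_i|\to\infty$, there are a subsequence and a vector $v\in\mathcal V$ such that, along the subsequence:*

1. *$\partial_vU(u_i+s)\to\bar U(v)$ and $\partial_vr(u_i+s)\to\bar r(v)$, uniformly for $s$ in bounded sets;*
2. *$R(u_i)\to\infty$ if $\bar r(v)>0$, and $R(u_i)$ is bounded if $\bar r(v)=0$.*

*Proof.* Fix representations of $U$ and $R$ in terms of finitely many exponential sums. Let $\Delta$ be the finite set of differences of any two exponents that occur in these sums. Let $\mathcal V$ contain one unit vector for each sign pattern $(\operatorname{sgn}\delta\cdot v)_{\delta\in\Delta}\in\{-1,0,1\}^\Delta$ that is realized by some $v\neq0$.

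Pass to a subsequence along which each $\delta\cdot u_i$ is bounded or tends to $\pm\infty$. Let $\Delta_0$ be the set of $\delta$ for which it is bounded. The orthogonal projection of $u_i$ onto $\operatorname{span}\Delta_0$ is then bounded.

Let $u_i'$ be the projection of $u_i$ onto the orthogonal complement. For large $i$, the vector $u_i'$ is nonzero, and $\delta\cdot u_i'$ has the sign of $\lim\delta\cdot u_i$ for each $\delta\notin\Delta_0$. Choose $v\in\mathcal V$ with the same sign pattern as $u_i'$. Then, for $\delta\in\Delta$,

$$
\delta\cdot u_i\ \text{ tends to }+\infty,\text{ is bounded, or tends to }-\infty,\ \text{ according as }\ \delta\cdot v>0,\ =0,\ \text{or}\ <0. \tag{4}
$$

Let $E=\sum c_\alpha e^{\alpha\cdot u}$ be one of the sums, and let $\alpha_E$ maximize $\alpha\cdot v$ among its exponents. The derivative $\partial_v\log E$ is the average of the numbers $\alpha\cdot v$ with weights proportional to $c_\alpha e^{\alpha\cdot u}$. By (4), the weight at $u_i+s$ of each non-maximizing exponent tends to zero, uniformly for bounded $s$. Thus $\partial_v\log E(u_i+s)\to\alpha_E\cdot v$. Part 1 follows by linearity.

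Also by (4), $\log E(u_i)=\alpha_E\cdot u_i+O(1)$. If $R=E/E'$, then

$$r(u_i)=(\alpha_E-\alpha_{E'})\cdot u_i+O(1),\qquad (\alpha_E-\alpha_{E'})\cdot v=\bar r(v).$$

Part 2 follows from (4). ∎

## 4. A Poincaré inequality for tame densities

Partition $\mathbb R^d$ into the shells $S_n=\{2^n\le R<2^{n+1}\}$, $n\ge0$. Let $\kappa$ be a Lipschitz constant for $U$ and $r$. If $u\in S_n$ and $|s|\le L2^{-n}$, then

$$|R(u+s)-R(u)|\le2^{n+1}(e^{\kappa L2^{-n}}-1)\le2(e^{\kappa L}-1).$$

Hence, for each $L$, there is an integer $J=J(L)$ such that

$$
u\in S_n,\ |s|\le L2^{-n}\quad\Longrightarrow\quad|\Phi(u+s)-\Phi(u)|\le J\ \text{ and }\ u+s\in S_n^*:=\bigcup_{|n'-n|\le J}S_{n'} . \tag{5}
$$

**Lemma 5.** *There are a ball $K$, positive numbers $t_n$ with $\sup_n2^nt_n<\infty$, and a measurable map $T:K^c\to\mathbb R^d$ with the following properties. For $u\in S_n\setminus K$, we have $Tu=u-t_nv$ for some $v\in\mathcal V$. For all $g\in L^2(\mu)$,*

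$$\int_{K^c}g(Tu)^2\,\mu(du)\le\tfrac14\int g^2\,d\mu .$$

*Proof.* For $v\in\mathcal V$, let $c(v)=\bar r(v)$ if this is positive, and let $c(v)=\bar U(v)$ otherwise. By Lemma 3, $c_*=\min_{\mathcal V}c(v)>0$. Fix $\ell$ so large that $4|\mathcal V|e^{-c_*\ell/2}\le1/4$. Call a step length $t$ *good at $u$* if

$$\Phi(u-tv)\le\Phi(u)-c_*\ell/2\quad\text{for some }v\in\mathcal V .$$

*Step 1: for all large $n$, the length $\ell2^{-n}$ is good throughout $S_n$.* Otherwise there are $u_i\in S_{n_i}$, with $n_i\to\infty$, at which $h_i=\ell2^{-n_i}$ is not good. Then $|u_i|\to\infty$. Take a subsequence and a vector $v$ from Lemma 4. Since $R(u_i)\to\infty$, we have $\bar r(v)>0$.

As $h_i\to0$, we have $U(u_i)-U(u_i-h_iv)\to0$. Also $h_iR(u_i)\ge\ell$, so

$$
R(u_i)-R(u_i-h_iv)=R(u_i)\big(1-e^{-h_i(\bar r(v)+o(1))}\big)\ge\ell\,(\bar r(v)+o(1)).
$$

Thus $h_i$ is good at $u_i$ for large $i$, a contradiction.

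Fix $n_0$ such that Step 1 applies for all $n\ge n_0$ and $e^{\kappa\ell2^{-n_0}}\le2$.

*Step 2: outside some ball $K$, the length $\ell$ is good throughout $\{R<2^{n_0}\}$.* Otherwise it fails at points $u_i$ with $|u_i|\to\infty$ and $R(u_i)<2^{n_0}$. Now Lemma 4 gives a vector $v$ with $\bar r(v)=0$. Integrating the directional derivatives gives

$$U(u_i)-U(u_i-\ell v)\to\ell\bar U(v),\qquad R(u_i-\ell v)/R(u_i)\to1 .$$

Since $R(u_i)$ is bounded, $\Phi(u_i)-\Phi(u_i-\ell v)\to\ell\bar U(v)\ge c_*\ell$. This is again a contradiction.

*Step 3: the map.* Put $t_n=\ell$ for $n<n_0$ and $t_n=\ell2^{-n}$ for $n\ge n_0$. Order $\mathcal V$. For $u\in S_n\setminus K$, let $Tu=u-t_nv$, where $v$ is the first vector showing that $t_n$ is good at $u$.

A point $z\in S_{n'}$ has at most $|\mathcal V|$ preimages in $\{R<2^{n_0}\}$. Any other preimage equals $z+\ell2^{-n}v$ with $|n-n'|\le1$, because such a step changes $R$ by a factor of at most two. So $z$ has at most $4|\mathcal V|$ preimages. Since $T$ is a translation on each of countably many measurable pieces,

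$$
\int_{K^c}g(Tu)^2\mu(u)\,du\le e^{-c_*\ell/2}\int_{K^c}g(Tu)^2\mu(Tu)\,du\le4|\mathcal V|e^{-c_*\ell/2}\int g^2d\mu .\qquad∎
$$

With $e_j$ the $j$-th coordinate vector, define

$$
\mathcal D_{j,L}(g)=\sum_{n\ge0}\ \sup_{|t|\le L2^{-n}}\int_{S_n}\big(g(u+te_j)-g(u)\big)^2\mu(du).
$$

**Proposition 6.** *For every tame $\mu$, there are $L$ and $C$ such that $\operatorname{Var}_\mu g\le C\sum_{j=1}^d\mathcal D_{j,L}(g)$ for all $g\in L^2(\mu)$.*

*Proof.* Define $\mathcal D_L$ like $\mathcal D_{j,L}$, but with the supremum over all shifts $s\in\mathbb R^d$ with $|s|\le L2^{-n}$. Let $\varrho$ be the radius of $K$. Take $L$ at least as large as $\sup_n2^nt_n$ and $2\varrho\sup_KR$.

Subtract a constant from $g$ so that $\int_Kg(u)\,du=0$. For $u\in K$, Jensen's inequality gives

$$g(u)^2\le|K|^{-1}\int_{|s|\le2\varrho}(g(u+s)-g(u))^2\,ds .$$

Every shell $S_n$ that meets $K$ has $2\varrho\le L2^{-n}$. Therefore $\|g1_K\|^2\le2^d\mathcal D_L(g)$.

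The form of $T$ gives $\|(g-g\circ T)1_{K^c}\|^2\le|\mathcal V|\,\mathcal D_L(g)$. By Lemma 5,

$$
\|g\|\le\|g1_K\|+\|(g-g\circ T)1_{K^c}\|+\tfrac12\|g\| .
$$

Hence $\operatorname{Var}_\mu g\le\|g\|^2\le C\,\mathcal D_L(g)$.

It remains to pass to coordinate shifts. For $|s|\le L2^{-n}$, put $s^j=(s_1,\dots,s_j,0,\dots,0)$. Then

$$
(g(u+s)-g(u))^2\le d\sum_{j=1}^d\big(g(u+s^{j-1}+s_je_j)-g(u+s^{j-1})\big)^2 .
$$

Integrate over $u\in S_n$, and substitute $z=u+s^{j-1}$ in the $j$-th term. By (5), $\mu(u)\le e^J\mu(z)$, and $z\in S_{n'}$ for some $n'$ with $|n'-n|\le J$. For such $n'$ we have $|s_j|\le2^JL\,2^{-n'}$. Taking suprema and summing over $n$ gives

$$\mathcal D_L(g)\le d\,e^J(2J+1)\sum_j\mathcal D_{j,2^JL}(g).\qquad∎$$

## 5. Proof of Theorem 1(a) and (b)

We state the next lemma for a general variable $\theta$, for use in Section 7.

**Lemma 7.** *Let $\pi(\theta,u)$ be a positive probability density, where $\theta$ ranges over any $\sigma$-finite measure space. Suppose that its $u$-marginal $\mu$ is tame and that, for every $L$,*

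$$
\sup_u\ \sup_{|s|\le L/R(u)}\mathbb E\Big[\,\big|\log\pi(\theta,u+s)-\log\pi(\theta,u)\big|\ \Big|\ u\Big]<\infty. \tag{6}
$$

*If $g\in L^2(\mu)$, and $\varphi\in L^2(\pi)$ does not depend on $u_j$, then $\mathcal D_{j,L}(g)\le C_L\|g-\varphi\|^2_{L^2(\pi)}$.*

*Proof.* Let $u\in S_n$ and $u'=u+te_j$, where $|t|\le L2^{-n}\le2L/R(u)$. By Jensen's inequality and (6),

$$
\int\min\{\pi(\theta,u),\pi(\theta,u')\}\,d\theta\ \ge\ \mu(u)\,\mathbb E\big[e^{-|\log\pi(\theta,u')-\log\pi(\theta,u)|}\mid u\big]\ \ge\ c\,\mu(u).
$$

Put $\psi=g-\varphi$. Then $g(u')-g(u)=\psi(\theta,u')-\psi(\theta,u)$ for every $\theta$. Hence

$$
c\,\mu(u)\,(g(u')-g(u))^2\le2\int(\psi^2\pi)(\theta,u)\,d\theta+2\int(\psi^2\pi)(\theta,u')\,d\theta .
$$

By (5), the integral of the right side over $u\in S_n$ is at most $4\int_{\{u\in S_n^*\}}\psi^2\,d\pi$, whatever the value of $t$. Each point lies in at most $2J+1$ of the sets $S_n^*$. Summing over $n$ finishes the proof. ∎

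**Proof of (a).** In model (2), $U_0$ and all the $\log w_k$ are Lipschitz. Thus

$$|\log\pi(\theta,u+s)-\log\pi(\theta,u)|\le C|s|+(e^{C|s|}-1)H(\theta,u).$$

By Lemma 2, $\mathbb E[H\mid u]=R+m/2$. Since $e^{CL/R}-1\le(e^{CL}-1)/R$ for $R\ge1$, condition (6) holds.

Let $g=P_0f$, which is a function of $u$. Apply Proposition 6, and then Lemma 7 with $\varphi=P_jf$. This gives

$$
\operatorname{Var}_\pi f=\|f-P_0f\|^2+\operatorname{Var}_\mu g\le\|f-P_0f\|^2+C\sum_{j=1}^d\|P_0f-P_jf\|^2 .
$$

Part (a) follows from the triangle inequality. ∎

**Proof of (b).** Let $f$ have mean zero. Put $f_{b+1}=f$ and $f_i=P_{B_i}f_{i+1}$, so that $f_1=Pf$. By Pythagoras' theorem,

$$\delta:=\|f\|^2-\|Pf\|^2=\sum_{i=1}^b\|f_{i+1}-f_i\|^2 .$$

If $j\in B_i$, then $f_i$ does not depend on coordinate $j$. So $\|f-P_jf\|^2\le\|f-f_i\|^2\le b\delta$. Part (a) now gives $\|f\|^2\le C(d+1)b\,\delta$, which is the required contraction.

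A random scan with probabilities $p_i>0$ has Dirichlet form $\sum_ip_i\|f-P_{B_i}f\|^2$. For $j\in B_i$ we have $\|f-P_jf\|\le\|f-P_{B_i}f\|$. So (a) gives a spectral gap. ∎

## 6. Proof of Theorem 1(c)

For $x\in\mathcal X_0$, let $\pi_{x,B}$ be the measure $\pi(z)\,dz_B$ on the slice $\{z:z_{B^c}=x_{B^c}\}$. For the empty block this means $\pi(x)\delta_x$. Let $Z_B(x)$ be its total mass, so that $P_B(x,\cdot)=\pi_{x,B}/Z_B(x)$.

Since $|U_0(u)|\le C(1+|u|)$, we have

$$e^{-CV}\le\pi\le e^{CV}\quad\text{on }\mathcal X_0. \tag{7}$$

**Lemma 8.** *There is $\varepsilon_0\in(0,1]$ such that, for every block $B$ and every $x\in\mathcal X_0$,*

$$e^{-CV(x)}\le Z_B(x)<\infty,\qquad (P_Be^{\varepsilon_0V})(x)\le e^{CV(x)} .$$

*Proof. Lower bound.* Write $x=(\theta,u)$ and let $|s|\le1$. Then $H(\theta,u+s)\le CH(x)$ and $R(u+s)\le CH(x)$. So $\pi(\theta,u+s)$ and $\mu(u+s)$ are both at least $e^{-CV(x)}$.

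If $0\notin B$, integrate the first of these over the unit ball in the $u$-coordinates belonging to $B$. If $0\in B$, integrate the second. An integral over no coordinates is read as evaluation. In both cases $Z_B(x)\ge e^{-CV(x)}$.

It now suffices to show that

$$\int e^{\varepsilon_0V}d\pi_{x,B}\le e^{CV(x)}. \tag{8}$$

*Case $0\notin B$.* By Fubini's theorem, there is $\theta^*$ with $\int\pi(\theta^*,u)\,du<\infty$. After normalization, $\pi(\theta^*,\cdot)$ is tame, with $H(\theta^*,\cdot)$ in the role of $R$. Lemma 3 gives

$$e^{-U_0(u)}\le Ce^{-c|u|}H(\theta^*,u)^{C_0}.$$

Since $q_k(\theta)\ge e^{-\Lambda(\theta)}$ for all $k$, we have $H(\theta^*,u)\le Ce^{\Lambda(\theta)}H(\theta,u)$. Hence

$$\pi(\theta,u)\le C\exp\{C_0\Lambda(\theta)-H(\theta,u)/2-c|u|\}.$$

As $\theta$ is fixed on the slice, (8) follows for $\varepsilon_0\le\min(1/2,c/2)$.

*Case $0\in B$.* Lemma 3 gives $\mu(u)\le Ce^{-R(u)/2-c|u|}$. Write $V=R+|u|+\sum_{k=0}^{k_0}Y_k$, where $Y_0=H-R$ and $Y_k=\max\{0,-\log q_k\}$ for $k\ge1$. We claim that

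$$\mathbb E[e^{Y_k/4}\mid u]\le e^{C(1+|u|)} .$$

For $k=0$ this follows from Lemma 2, and for constant $q_k$ it is trivial. Otherwise $q_k\ge l^2$ for some nonconstant affine function $l$. Given $u$, the variable $l(\theta)$ is Gaussian. Its standard deviation $\varsigma$ is at least $e^{-C(1+|u|)}$, because $\|A^\top WA\|\le e^{C(1+|u|)}$. Bounding its density on $[-1,1]$ gives $\mathbb E[|l|^{-1/2}\mid u]\le1+2/\varsigma$. This proves the claim.

For $\varepsilon\le1/(4k_0+4)$, Hölder's inequality now gives

$$\mathbb E[e^{\varepsilon V}\mid u]\le\exp\{\varepsilon R(u)+C\varepsilon(1+|u|)\},$$

with $C$ independent of $\varepsilon$. For small $\varepsilon_0$, it follows that $\mu(u)\,\mathbb E[e^{\varepsilon_0V}\mid u]\le Ce^{-c|u|/2}$. Integrating over the $u$-coordinates in $B$ gives (8). ∎

In particular, every update is well defined on $\mathcal X_0$ and stays in $\mathcal X_0$ almost surely.

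**Lemma 9.** *Fix any finite sequence of blocks, with union $I$. There are $C,\varepsilon>0$ such that the following holds for all $x\in\mathcal X_0$ and $t\ge0$. The law obtained by applying these updates to $x$ is the sum of a measure bounded by $e^{Ct}\pi_{x,I}$ and a measure of mass at most $Ce^{V(x)-\varepsilon t}$.*

*Proof.* Updating part of a block immediately before updating the whole block does not change the resulting law. By inserting such updates, we may assume that each block $B_i$ is either disjoint from, or contained in, $I_{i-1}:=B_1\cup\dots\cup B_{i-1}$. Let $z_0=x,z_1,\dots,z_b$ be the successive states.

By Lemma 8 and Jensen's inequality, there is $C_1\ge1$ such that $P_Be^{\varepsilon V}\le e^{C_1\varepsilon V}$ for all $\varepsilon\in(0,\varepsilon_0]$. Take $\varepsilon=\varepsilon_0C_1^{-b}$ and iterate. This gives $\mathbb Ee^{\varepsilon V(z_i)}\le e^{V(x)}$ for each $i$, so

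$$\mathbb P\big(\max_iV(z_i)>t\big)\le(b+1)e^{V(x)-\varepsilon t}.$$

Let $\zeta_i$ be the law of $z_i$ restricted to the event that $V(z_0),\dots,V(z_i)\le t$. We show by induction that $\zeta_i\le e^{Ct}\pi_{x,I_i}$, with $C$ depending on $i$. For $i=0$ this follows from (7).

If $B_i\subseteq I_{i-1}$, then $P_{B_i}$ preserves $\pi_{x,I_{i-1}}=\pi_{x,I_i}$, so the bound persists.

If $B_i$ is disjoint from $I_{i-1}$, then $P_{B_i}$ maps $1_{\{V\le t\}}\pi_{x,I_{i-1}}$ to a measure with a density relative to $\pi_{x,I_i}$. At a point $z'$ this density equals

$$1_{\{V(z)\le t\}}\,\pi(z)/Z_{B_i}(z),$$

where $z$ is $z'$ with its $B_i$-coordinates reset to those of $x$. By (7) and Lemma 8, it is at most $e^{Ct}$. This completes the induction. ∎

**Proof of (c).** Suppose that a probability measure $\zeta$ is the sum of a measure bounded by $h\pi$, for a constant $h$, and a measure of mass at most $\delta$. Apply (b) to centred indicator functions and use the Cauchy–Schwarz inequality. This gives

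$$\|\zeta P^n-\pi\|_{\rm TV}\le h\rho^n+\delta. \tag{9}$$

When the blocks cover all coordinates, $\pi_{x,I}=\pi$. So Lemma 9 gives

$$\|P^{n+1}(x,\cdot)-\pi\|_{\rm TV}\le e^{Ct}\rho^n+Ce^{V(x)-\varepsilon t}.$$

Take $t=n\log(1/\rho)/(2C)$. This completes the proof of Theorem 1. ∎

## 7. Applications

### 7.1 The horseshoe

Put $\phi=\sigma^{-2}$, $\xi=\tau^{-2}$ and $\eta_j=\lambda_j^{-2}$. The posterior density of $(\beta,\phi,\xi,\eta)$ in (1) is proportional to

$$
\phi^{a_0+(N+p)/2-1}\,e^{-\phi Q}\ \frac{\xi^{(p-1)/2}}{1+\xi}\prod_{j=1}^p\frac1{1+\eta_j},\qquad Q=b_0+\tfrac12|y-X\beta|^2+\tfrac12\sum_j\xi\eta_j\beta_j^2 . \tag{10}
$$

It is proper for all data if $a_0,b_0>0$, because the likelihood is at most $\sigma^{-N}$.

Under the Jeffreys prior $a_0=b_0=0$, it is proper for almost every $y$. Indeed, the marginal likelihood is then proportional to $\int_0^\infty t^{N-1}h(ty)\,dt$, where $h$ is the prior predictive density of $y/\sigma$. Integration in polar coordinates shows that this is finite for almost every $y$.

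**Theorem 10.** *Let $N,p,X,y$ be arbitrary, and suppose that the posterior (10) is proper.*

1. *Theorem 1 applies to every Gibbs sampler for (10) that updates $\beta$ jointly, with any order and any blocking, with or without the usual auxiliary variables. This includes the samplers of [14] and [4]. It also applies to Algorithm 2.1 of [9]. Geometric convergence holds from every start with all $\beta_j\ne0$ and $b_0+|y-X\beta|^2>0$. It holds from every start if $\beta$ is in the first block.*
2. *Consider the exact algorithm of [12], in which $\log\xi$ is updated by Gaussian random-walk Metropolis with $(\beta,\sigma^2)$ integrated out. For any fixed proposal variance, it is geometrically ergodic from every initial $(\xi,\eta)$.*

*Proof of part 1.* With $\theta=\beta$ and logarithmic coordinates for the scales, (10) has the form (2). The auxiliary variables come from the identity

$$(1+\eta)^{-1}=\int_0^\infty e^{-\omega(1+\eta)}\,d\omega,$$

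applied to any of $\eta_1,\dots,\eta_p,\xi$. Each one adds a coordinate $\log\omega$, and adds the term $\omega(1+\eta)\in\mathcal S$ to $H$. So the form (2) is preserved. The reparametrization $\tilde\lambda_j=\tau\lambda_j$ of [9] is linear in logarithmic coordinates, and also preserves (2). ∎

*Proof of part 2.* Now let $u=(\log\xi,\log\eta)$ and $\vartheta=(\beta,\phi)$, and let $\mu$ be the marginal density of $u$. The $u$-chain has kernel $GM$. The kernel $G$ draws $\vartheta\mid u$ and then $\eta\mid\vartheta,\xi$. The kernel $M$ is the Metropolis update of $u_1=\log\xi$, with target $\mu$ and centred Gaussian increment density $q$. It suffices to treat this chain, since $\vartheta$ is drawn from its exact conditional law.

*The marginal.* Integrate out $\beta$ and then $\phi$, applying (3) to $Q$. For some $U_1\in\mathcal L$, this gives

$$\mu\propto e^{-U_1}D_0^{-1/2}(D_1/D_0)^{-a_0-N/2}.$$

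Propriety forces $D_1\not\equiv0$. Hence $\log\mu\in\mathcal L$. So $\mu$ is tame with $R\equiv1$, and $\log\mu$ is Lipschitz.

A shift of $u$ by $s$ changes the joint log-density by at most $C|s|+(e^{C|s|}-1)\phi Q$. Also $\mathbb E[\phi Q\mid u]=a_0+(N+p)/2$. So (6) holds.

*The two Dirichlet forms.* Both $G$ and $M$ are self-adjoint contractions on $L^2(\mu)$. With $\varphi=\mathbb E[g\mid\vartheta,\xi]$, we have $\langle g,Gg\rangle=\|\varphi\|^2\ge0$ and $\langle g,(I-G)g\rangle=\|g-\varphi\|^2$. Lemma 7 therefore gives

$$\mathcal D_{j,L}(g)\le C\langle g,(I-G)g\rangle\qquad(j\ge2).$$

Because $\log\mu$ is Lipschitz,

$$\langle g,(I-M)g\rangle\ge c\int_{|s|\le L+1}\int(g(u+se_1)-g(u))^2\,\mu(du)\,ds .$$

For $|t|\le L$, compare both $g(u)$ and $g(u+te_1)$ with $g(u+se_1)$, and average over $s\in[0,1]$. Using $\mu(u)\le C\mu(u+te_1)$, we obtain $\mathcal D_{1,L}(g)\le C\langle g,(I-M)g\rangle$. Proposition 6 now gives

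$$c\operatorname{Var}_\mu g\le\langle g,(I-G)g\rangle+\langle g,(I-M)g\rangle. \tag{11}$$

*Contraction.* The operator $M$ is positive semidefinite, by an argument from [3]. Indeed, with $g_h=g1_{\{\mu>h\}}$, dropping the rejection term gives

$$\langle g,Mg\rangle\ge\int_0^\infty\!\!\iint g_h(u)\,g_h(u+se_1)\,q(s)\,ds\,du\,dh\ge0,$$

because $q$ has a positive Fourier transform.

Let $g$ have mean zero, and put $g'=Mg$. On $[0,1]$ we have $1-x^2\ge1-x\ge x^2(1-x)$. So the spectral theorem and (11) give

$$
\|g\|^2-\|GMg\|^2\ge\langle g',(I-M)g'\rangle+\langle g',(I-G)g'\rangle\ge c\|g'\|^2\ge c\|GMg\|^2 .
$$

Thus $\|GMg\|\le\rho\|g\|$ for some $\rho<1$.

*Every starting point.* Let $\mu_0$ be the measure with density $\mu$ on the slice where $\xi$ has its initial value. It is finite by Lemma 3. Below, $C'$ denotes constants that may depend on the starting point.

Apply Lemma 9 to (10), with the blocks $(\beta,\phi)$ and $\eta$. After the first $G$-step, the law of $u$ is bounded by $e^{Ct}\mu_0$, apart from mass at most $C'e^{-\varepsilon t}$.

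We have $\mu_0G=\mu_0$. Since $\log\mu$ is Lipschitz, the probability that $M$ accepts is at least some $\alpha\in(0,1)$ at every state. Separating rejections from acceptances gives

$$\mu_0M\le(1-\alpha)\mu_0+(\sup q)\,\mu .$$

Hence $\mu_0M(GM)^{n-1}\le(1-\alpha)^n\mu_0+\alpha^{-1}(\sup q)\,\mu$. By the argument for (9), the total variation distance after $2n$ iterations is at most

$$C'\big(e^{Ct}\rho^n+e^{Ct}(1-\alpha)^n+e^{-\varepsilon t}\big).$$

Take $t$ to be a small fixed multiple of $n$. The resulting geometric rate does not depend on the starting point. ∎

The same proof applies when the half-Cauchy priors are replaced by arbitrary half-$t$ or beta-prime priors.

### 7.2 Linear mixed models

Consider $y=X\beta+\sum_{i=1}^kZ_i\alpha_i+e$, with independent $\alpha_i\sim \mathrm N(0,\sigma_i^2I_{n_i})$ and $e\sim \mathrm N(0,\sigma_0^2I_{n_0})$. Let the prior be flat in $\beta$ and proportional to $\prod_{i=0}^k(\sigma_i^2)^{-a_i-1}e^{-b_i/\sigma_i^2}$.

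Román and Hobert [17] study the sampler that draws $\theta=(\beta,\alpha)$ and then all the variances. To make it well defined, they assume:

- $X$ has full column rank;
- $b_i\ge0$ for $i\ge1$, and $n_i+2a_i>0$ for $i\ge0$;
- $2b_0+\min_\theta|y-X\beta-\sum_iZ_i\alpha_i|^2>0$.

**Corollary 11.** *Under these standing assumptions, the sampler is geometrically ergodic, from every starting point, if and only if the posterior is proper.*

*Proof.* Put $u_i=-\log\sigma_i^2$. A proper posterior has the form (2), with $U_0$ affine and

$$
H=e^{u_0}\Big(b_0+\tfrac12\big|y-X\beta-\textstyle\sum_iZ_i\alpha_i\big|^2\Big)+\displaystyle\sum_{i=1}^ke^{u_i}\big(b_i+\tfrac12|\alpha_i|^2\big).
$$

The first block is $\theta$, so Theorem 1(c) applies from every start. Conversely, if the posterior is improper, the chain is not positive recurrent [17, Section 2]. ∎

For example, consider the one-way model with the standard diffuse prior, at least three groups, and exactly one more observation than groups. This case is singled out in [17] as not covered there. Corollary 11 covers it.

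Heavy tails are modelled by multiplying individual precisions by latent weights. Gamma weights (Student-$t$), beta weights (slash) and GIG weights all preserve the form (2). So does a Gaussian prior on $\beta$. For these laws, with fixed tail parameters, Theorem 1 applies to the three-block sampler of [8] whenever the posterior is proper. Conditions (A1), (C1), (C2) and (H2) of that paper are then unnecessary. Weights may also be shared between errors and random effects, a case excluded in [8].

### 7.3 Multivariate Student-$t$ regression

Let $y_i\mid B,\Sigma,w_i\sim \mathrm N_k(B^\top x_i,\Sigma/w_i)$ and $w_i\sim\mathrm{Gamma}(\nu/2,\nu/2)$, independently for $i\le N$, with $x_i\in\mathbb R^p$. Take the prior $|\Sigma|^{-a}$. The data augmentation algorithm draws $w$ given $(B,\Sigma)$, and then $(B,\Sigma)$ given $w$.

For $a=(k+1)/2$, the results of [18, 11] require $\nu>N-p+2$. Hamura [10, Proposition 5.1] gave milder sufficient conditions for that prior. The following statement includes those cases and holds for every $a$ and every data set.

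**Corollary 12.** *For every $\nu>0$, the algorithm is geometrically ergodic from every start whenever the posterior is proper.*

*Proof.* Let $u=\log w$, $\theta=(B,\Sigma)$ and $W=\operatorname{diag}(w)$. Let $X$ and $Y$ have rows $x_i^\top$ and $y_i^\top$. Put $D_0=\det(X^\top WX)$, $D_1=\det([X\ Y]^\top W[X\ Y])$ and $f=N-p+2a-k-1$.

The matrix normal and inverse Wishart integrals are finite only if $[X\ Y]$ has full column rank and $f>k-1$. In that case they give

$$\mu(u)\propto D_0^{-k/2}(D_1/D_0)^{-f/2}\prod_iw_i^{(\nu+k)/2}e^{-\nu w_i/2}.$$

By the Cauchy–Binet formula, $\mu$ is tame with $R=1+\frac\nu2\sum_iw_i$.

Let $\delta_i=(y_i-B^\top x_i)^\top\Sigma^{-1}(y_i-B^\top x_i)$. The terms of the joint log-density that involve $u$ are

$$\tfrac{\nu+k}2\sum_iu_i-\tfrac12\sum_iw_i(\nu+\delta_i).$$

The matrix normal and Wishart means give $\mathbb E[\sum_iw_i\delta_i\mid u]=(p+f)k$. So (6) holds, and the proofs of Theorem 1(a) and (b) apply unchanged.

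From a fixed $\theta$, the first weights are independent gamma variables of shape $(\nu+k)/2>1/2$. Hence $\mathbb Ee^{|u|/4}<\infty$. The density of this first $u$ relative to $\mu$ is at most $C_\theta e^{C|u|}$. Split its law according to whether $|u|\le t$, apply (9), and take $t$ to be a small multiple of $n$. ∎

## 8. Scope

The constants come from compactness arguments and depend on the data and the dimension. The results establish geometric convergence, but do not give numerical mixing times.

The joint update of the Gaussian variables cannot be dropped from Theorem 1. Consider $y=x+z_1$ and $x=\vartheta+z_2$, with $z_1$ Cauchy, $z_2$ Gaussian and a flat prior on $\vartheta$. After adding the Cauchy mixing variable, this model has the form (2) with $\theta=(x,\vartheta)$. Papaspiliopoulos and Roberts [16] showed that updating $x$ and $\vartheta$ alternately is not geometrically ergodic.

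## References

1. E. Awadelkarim, D. Bolin, X. Jin, A. B. Simas, J. Wallin. Geometric ergodicity of Gibbs samplers for linear latent models with GIG variance mixtures. arXiv:2602.07944 (2026).
2. D. Bakry, F. Barthe, P. Cattiaux, A. Guillin. A simple proof of the Poincaré inequality for a large class of probability measures. *Electron. Commun. Probab.* 13 (2008).
3. P. H. Baxendale. Renewal theory and computable convergence rates for geometrically ergodic Markov chains. *Ann. Appl. Probab.* 15 (2005).
4. S. Bhattacharya, K. Khare, S. Pal. Geometric ergodicity of Gibbs samplers for the horseshoe and its regularized variants. *Electron. J. Stat.* 16 (2022).
5. N. Biswas, A. Bhattacharya, P. E. Jacob, J. E. Johndrow. Coupling-based convergence assessment of some Gibbs samplers for high-dimensional Bayesian regression with shrinkage priors. *J. R. Stat. Soc. B* 84 (2022).
6. C. M. Carvalho, N. G. Polson, J. G. Scott. The horseshoe estimator for sparse signals. *Biometrika* 97 (2010).
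7. I. Chlebicka, K. Łatuszyński, B. Miasojedow. Solidarity of Gibbs samplers: the spectral gap. *Ann. Appl. Probab.* 35 (2025).
8. R. de la Cruz, N. Humeniy. Geometric ergodicity of the Gibbs sampler for linear mixed models with heavy-tailed errors and random effects. arXiv:2612.02663 (2026). See also arXiv:2611.05600 and arXiv:2611.28413.
9. Y. Hamura. Geometric ergodicity of Gibbs algorithms for a normal model with a global-local shrinkage prior. arXiv:2503.00538 (2025).
10. Y. Hamura. A short note on the efficiency of Markov chains for Bayesian linear regression models with heavy-tailed errors. arXiv:2410.17070 (2024).
11. J. P. Hobert, Y. J. Jung, K. Khare, Q. Qin. Convergence analysis of MCMC algorithms for Bayesian multivariate linear regression with non-Gaussian errors. *Scand. J. Stat.* 45 (2018).
12. J. E. Johndrow, P. Orenstein, A. Bhattacharya. Scalable approximate MCMC algorithms for the horseshoe prior. *J. Mach. Learn. Res.* 21 (2020).
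13. X. Mak, J. P. Hobert. Extensions of the solidarity principle of the spectral gap for Gibbs samplers to their blocked and collapsed variants. arXiv:2601.06745 (2026).
14. E. Makalic, D. F. Schmidt. A simple sampler for the horseshoe estimator. *IEEE Signal Process. Lett.* 23 (2016).
15. L. Nilsson, M. Passare. Mellin transforms of multivariate rational functions. *J. Geom. Anal.* 23 (2013).
16. O. Papaspiliopoulos, G. O. Roberts. Stability of the Gibbs sampler for Bayesian hierarchical models. *Ann. Statist.* 36 (2008).
17. J. C. Román, J. P. Hobert. Convergence analysis of the Gibbs sampler for Bayesian general linear mixed models with improper priors. *Ann. Statist.* 40 (2012).
18. V. Roy, J. P. Hobert. On Monte Carlo methods for Bayesian multivariate regression models with heavy-tailed errors. *J. Multivariate Anal.* 101 (2010).
19. G. W. Stewart. On scaled projections and pseudoinverses. *Linear Algebra Appl.* 112 (1989).
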